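\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{convention}[thm]{Convention}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{nota}[thm]{Notation}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Def}{\textbf}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sm}{\wedge}
\newcommand{\la}{\lambda}
\newcommand{\io}{\iota}
\newcommand{\Si}{\Sigma}
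\newcommand{\Ga}{\Gamma}
\newcommand{\br}{\bar{\rho}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Nm}{\mathrm{Nm}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[The generating hypothesis and mod $p$ $K$-theory]{The generating hypothesis and mod $p$ $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freyd's generating hypothesis predicts that a map between finite spectra is null if it is zero on homotopy groups. Let $p$ be an odd prime. We prove that a map between arbitrary finite spectra which is zero on mod $p$ homotopy is zero on mod $p$ $K$-theory. Consequently, the composite of two ghosts between finite spectra vanishes in mod $p$ $K$-theory. We also prove that a single ghost between finite spectra killed by $p$ vanishes in integral $K$-theory. The analogous statements fail $K(1)$-locally and on the Adams--Novikov $E_2$ term. The proof rests on the failure of the telescope conjecture, from which we deduce that no open group of Adams operations acts trivially on the mod $p$ $K$-theory of the $T(2)$-local sphere.
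\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A map of spectra is a \emph{ghost} if it induces zero on homotopy groups. Ghosts are the null maps of a projective class~\cite{Chr98}, whose Adams spectral sequence has the form
\[
E_2^{s,t} = \Ext^{s}_{\pi_* S}(\Si^t \pi_* X, \pi_* Y) \Longrightarrow [\Si^{t-s} X, Y].
\]
Christensen and Frankland~\cite{CF17} showed that the differentials in any such spectral sequence are higher Toda brackets. For this particular one, the basic question is how much lies above the $0$-line. Freyd's generating hypothesis~\cite{Fre66} answers that nothing does when $X$ and $Y$ are finite: every ghost between finite spectra should be null. Freyd showed that the $\pi_* S$-module $\pi_* X$ would then determine a finite spectrum $X$, and with it all of its Toda brackets and Adams differentials.

The hypothesis has been open for sixty years. The main positive result is due to Devinatz~\cite{Dev90}: at an odd prime, a ghost from a finite spectrum \emph{to the sphere} becomes null after $K$-localization. For general targets, the natural approximations to the hypothesis are false. It fails in the $K(n)$-local category~\cite{Bar17}. Ma and Xu~\cite{MX26} recently showed that it fails on the Adams--Novikov $E_2$ term, where Adams operations give ghosts on finite objects killed by $p$. These algebraic ghosts are visible in $K$-theory and can have arbitrarily many non-zero powers. Since they come from maps of finite spectra, they are natural candidates for counterexamples to the hypothesis itself.

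The goal of this paper is to show that the stable homotopy category behaves differently from these approximations. For arbitrary finite source and target, mod $p$ homotopy detects every map that mod $p$ $K$-theory detects. The homotopy classes that do the detecting come from the disproof of the telescope conjecture by Burklund, Hahn, Levy and Schlank~\cite{BHLS23}.

\subsection*{Organization and main results}

Our main result is Theorem~\ref{th:main}, which says the following.

\begin{thm*}
Let $p$ be an odd prime, and let $f \colon X \to Y$ be a map of finite spectra.
\begin{enumerate}
\item If $f$ is zero on mod $p$ homotopy, then $f$ is zero on mod $p$ $K$-theory.
\item If $f$ is a composite of two ghosts between finite spectra, then $f$ is zero on mod $p$ $K$-theory.
\item If $f$ is a ghost and the identity maps of $X$ and $Y$ are killed by $p$, then $f$ is zero on integral $K$-theory.
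\end{enumerate}
\end{thm*}

This does not settle the generating hypothesis. We show that $f$ vanishes in $K$-theory, not that $f$ is null, and we prove nothing at the prime $2$.

The theorem is deduced from a statement about the $T(2)$-local sphere, which combines Theorem~\ref{th:T2} and Corollary~\ref{co:product}.

\begin{thm*}
Let $p$ be an odd prime. No open subgroup of the group $\Z_p^\times$ of Adams operations acts trivially on the mod $p$ $K$-homology of $L_{T(2)} S$. The same holds for a suitable countable product of spheres.
\end{thm*}

By contrast, for $p \geq 5$ the $K(1)$-localization of $L_{K(2)} S$ is a wedge of two $K(1)$-local spheres; see~\cite{Beh12}. The telescope conjecture at height $2$ thus fails by an infinite amount even after $K(1)$-localization.

Section~\ref{se:background} fixes notation and states the results that we quote. In Section~\ref{se:tower}, we associate Euler classes to the cyclotomic extensions of $L_{T(2)} S$, and show that they are not uniformly nilpotent, in a strong sense. This is a statement at height $2$. Section~\ref{se:power} carries it down to height $1$ using power operations. The key step is Proposition~\ref{pr:uniform}: if a certain Euler class is killed by some power of $v_1$, then it is killed by a power which does not depend on the ring. Section~\ref{se:Adams} translates the outcome into Adams operations. Section~\ref{se:ghosts} proves the main theorem and gives examples, including the maps underlying the ghosts of Ma and Xu.

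\subsection*{Related work}

Hovey~\cite{Hov07} discusses consequences of the generating hypothesis. Its algebraic analog was proposed by Barthel and Heard~\cite{BH18}. Motivic and equivariant analogs are disproved in~\cite{MX26} and~\cite{MSXZ26}. The chromatic approach of Devinatz and Hopkins~\cite{Dev98} treats maps to the sphere and relies on the telescope conjecture. Here we use that conjecture at height $1$, where it is true, and its failure at height $2$.

Several ideas are borrowed. Lowering the exponent of $v_1$ with the total power operation, as in Proposition~\ref{pr:Tate-vanishes}, is the method of Hahn~\cite{Hah16}. Lemma~\ref{le:Mahowald} is a form of the principle that the root invariant raises chromatic height~\cite{MR93}, phrased equivariantly as in~\cite{BG95}. Using cyclotomic extensions as a source of elements in telescopic homotopy groups is an idea from work announced by Burklund, Carmeli, Hahn, Levy, Schlank and Yanovski on the growth of the stable stems. We use none of the results of that work.

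\section{Background}\label{se:background}

In this section, we set up notation and collect what we need from the literature. Throughout, $p$ is an odd prime and spectra are $p$-local.

\begin{nota}
Let $V = S/p$, with unit $\io \colon S \to V$ and unital multiplication $\mu \colon V \sm V \to V$. Let $v \colon \Si^d V \to V$ be the Adams map, where $d = 2p-2$, and let $M = V/v$, a finite spectrum of type $2$. Write $\one = L_{T(2)} S$. Write $KU$ for $p$-adic $K$-theory and $K = KU \sm V$ for mod $p$ $K$-theory. The group $\Ga = \Z_p^\times$ acts on both by Adams operations, and $\psi$ denotes the operation given by a topological generator.
\end{nota}

\begin{convention}
Group actions are Borel actions unless we say otherwise. For a representation $U$, let $a_U \colon S^0 \to S^U$ be the Euler class, with fiber $S(U)_+$. Let $\la$ be the standard character of the circle $\T$. We write $N\la$ for a direct sum and $\la^p$ for a tensor power. Let $\rho = 1 + \br$ be the real regular representation of $C_p$. Then $\br$ is a sum of $(p-1)/2$ non-trivial complex characters.
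\end{convention}

We use three standard facts about a compact Lie group $G$.
\begin{itemize}
\item If $G$ acts freely on $S(U)$, then $X^{tG} = \colim_N (X \sm S^{NU})^{hG}$, and the fiber of $X^{hG} \to X^{tG}$ is the norm map $\Si^{\dim G} X_{hG} \to X^{hG}$ for the abelian groups $G$ that occur below.
\item If $Q$ is a finite free $G$-spectrum, then $X \mapsto (X \sm Q)^{hG}$ commutes with smashing with any spectrum.
\item If $Q$ is finite free and $U \neq 0$, then $a_U^N \sm Q$ is null for large $N$.
\end{itemize}

\begin{thm}[\cite{Bou79}, \cite{Mil81}]\label{th:height1}
We have $L_1 V \simeq v^{-1} V$. If $W$ is killed by $p$, then $L_1 W$ is the fiber of $\psi - 1$ acting on $KU \sm W$. The unit map $\pi_0 L_{K(1)} S \to \pi_0 KU = \Z_p$ is an isomorphism.
\end{thm}

\begin{thm}[\cite{HS98}]\label{th:HS}
An element in the homotopy of a ring spectrum is nilpotent if its image in $K(n)$-homology is nilpotent for all $0 \leq n \leq \infty$. Any map between finite spectra with $v_n$-self maps commutes with suitable powers of those self maps. In particular, two $v_n$-self maps of a finite spectrum have a common power.
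\end{thm}

\begin{thm}[\cite{GS96}, \cite{Kuh04}, \cite{CSY21}]\label{th:Tate}
Let $G$ be a finite group. Then $K^{tG} = 0$. For a $T(n)$-local spectrum $X$ with $G$-action, the norm $\Nm \colon X_{hG} \to X^{hG}$ is a $T(n)$-equivalence. When $G = C_p$ acts trivially, the composite
\[
X \to X^{hC_p} \xrightarrow{\Nm^{-1}} L_{T(n)} X_{hC_p} \to X
\]
is multiplication by an element $|BC_p|_n \in \pi_0 L_{T(n)} S$, whose image in Morava $E$-theory of height $n$ is $p^{n-1}$.
\end{thm}

\begin{lem}\label{le:Euler-nilpotent}
Let $U$ be a representation of $C_p$ with free action on $S(U)$. For large $N$, the map $a_U^N \colon M \sm \one \to M \sm \one \sm S^{NU}$ is null as a $C_p$-map of $\one$-modules.
\end{lem}

\begin{proof}
The spectrum $\one^{tC_p}$ is a $\one$-module, so $\End(M) \sm \one^{tC_p}$ is $T(2)$-local. It is also $T(2)$-acyclic by Theorem~\ref{th:Tate}, hence zero. So the identity of $M$ dies at a finite stage of the colimit $\colim_N (\End(M) \sm \one \sm S^{NU})^{hC_p}$.
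\end{proof}

The last result is the form in which we use the failure of the telescope conjecture.

\begin{thm}[\cite{CSY24}, {\cite[\S 6]{BHLS23}}]\label{th:cyclotomic}
There is a tower of $T(2)$-local $E_\infty$-rings $\one = B_0 \to B_1 \to \cdots$, together with an action of $C_{p^k} \subset \T$ on $B_k$, such that:
\begin{enumerate}
\item The map $\one \to B_k^{hC_{p^k}}$ is an equivalence.
\item The map $B_{k-1} \to B_k$ is equivariant along the $p^{\text{th}}$ power map $C_{p^k} \to C_{p^{k-1}}$.
\item There is a non-zero $T(2)$-local spectrum $W$ such that $W \sm \colim_k B_k$ is $T(2)$-acyclic.
\end{enumerate}
\end{thm}

Indeed, Carmeli, Schlank and Yanovski construct a tower of $(\Z/p^{k+1})^\times$-Galois extensions $\one[\omega^{(2)}_{p^{k+1}}]$, and $B_k$ is the fixed point spectrum for the subgroup of order $p-1$. Burklund, Hahn, Levy and Schlank show that not every $T(2)$-local spectrum is cyclotomically complete. This means that the colimit of the tower has a non-zero acyclic object. Since $\colim_k B_k$ is a retract of that colimit, we get (3).

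\section{Euler classes of the cyclotomic tower}\label{se:tower}

In this section, we assemble the rings $B_k$ into a single ring with circle action, and show that its Tate construction is non-zero even after smashing with $K(2)$.

\begin{defn}
Let $R_k = \Map_{C_{p^k}}(\T, B_k)$ be the $E_\infty$-ring with $\T$-action coinduced from $B_k$, and let $R = \prod_{k \geq 0} R_k$.
\end{defn}

These rings are $T(2)$-local. Coinduction is a finite limit, so
\begin{equation}\label{eq:coinduction}
(Z \sm R_k)^{h\T} \simeq (Z \sm B_k)^{hC_{p^k}}
\end{equation}
for every spectrum $Z$ with $\T$-action. In particular, $R^{h\T} \simeq \prod_{k \geq 0} \one$.

\begin{lem}\label{le:not-nilpotent}
For every $N$, the class $a_\la^N$ is non-zero in $K(2)_0 (R \sm S^{N\la})^{h\T}$.
\end{lem}

\begin{proof}
Suppose otherwise. The ring spectrum $\bigoplus_{j \geq 0} \End(M) \sm (R \sm S^{j\la})^{h\T}$ is $K(n)$-acyclic for $n \neq 2$. By Theorem~\ref{th:HS}, its element $\id_M \sm a_\la$ is nilpotent. So there is one integer $N$ such that
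\[
a_\la^N \colon M \sm \one \to M \sm (B_k \sm S^{N\la})^{hC_{p^k}}
\]
is null for all $k$. Then $M \sm \one$ is a retract of the fiber $M \sm (B_k \sm S(N\la)_+)^{hC_{p^k}}$. The sphere $S(N\la)$ is a free $C_{p^k}$-complex of dimension $2N-1$, so this fiber has a filtration of length $2N$ whose subquotients are $B_k$-modules.

Write $\otimes$ for the $T(2)$-local smash product, and let $I_k$ be the fiber of $\one \to B_k$. The map $I_k \otimes Z \to Z$ is null for every $B_k$-module $Z$. Therefore
\[
I_k^{\otimes 2N} \otimes (M \sm \one) \to M \sm \one
\]
is null for all $k$.

Let $W$ be as in Theorem~\ref{th:cyclotomic}(3). Then $\colim_k I_k^{\otimes 2N} \otimes W \to W$ is a $T(2)$-equivalence. The functor $\pi_*(M \sm -)$ preserves filtered colimits of $T(2)$-local spectra. So every element of $\pi_*(M \sm W)$ lifts to $I_k^{\otimes 2N} \otimes (M \sm W)$ for some $k$, and is therefore zero. This gives $W = 0$, a contradiction.
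\end{proof}

The lemma says that $K(2) \sm R^{t\T} \neq 0$. To move $K(2)$ inside the Tate construction, we use the fact that the tower can be shifted.

\begin{prop}\label{pr:Tate-nonzero}
The spectrum $(K(2) \sm R)^{t\T}$ is non-zero.
\end{prop}

\begin{proof}
Let $[p] \colon \T \to \T$ be the $p^{\text{th}}$ power map. Theorem~\ref{th:cyclotomic}(2) gives equivariant ring maps $[p]^* R_{k-1} \to R_k$ for $k \geq 1$. There is also a map $[p]^* R_0 \to R_0$ induced by $[p]$. Together these define an equivariant ring map $[p]^* R \to R$, and so natural maps
\[
\sigma \colon (Z \sm R)^{h\T} \to ([p]^* Z \sm R)^{h\T}.
\]
They take $a_\la$ to $a_{\la^p}$. On $R^{h\T} = \prod_k \one$, the map $\sigma$ is the shift $(x_0, x_1, \ldots) \mapsto (x_0, x_0, x_1, \ldots)$.

Let $I \subseteq K(2)_* R^{h\T}$ be the set of classes killed by a power of $a_\la$. This is the image of $K(2)_* \Si R_{h\T}$ under the norm. We claim that $\sigma(I) \subseteq I$. Since $S(\la^p) = \T/C_p$, Lemma~\ref{le:Euler-nilpotent} shows that $a_\la^N$ is null on $M \sm \one \sm S(\la^p)_+$ for some $N$. Hence $a_\la^N \sm M \sm \one$ factors through $a_{\la^p} \sm M \sm \one$. If $a_\la^r x = 0$, then $a_{\la^p}^r \, \sigma(x) = 0$. So $a_\la^{Nr} \sigma(x)$ is zero after tensoring with $K(2)_* M$, hence is zero. This proves the claim.

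Now suppose that $(K(2) \sm R)^{t\T} = 0$. Then the composite
\[
K(2)_* \Si R_{h\T} \to K(2)_* R^{h\T} \xrightarrow{\ \varphi\ } \pi_* (K(2) \sm R)^{h\T}
\]
is an isomorphism, being the norm of $K(2) \sm R$. So $\varphi$ restricts to an isomorphism on $I$, and there is a unique $\varepsilon \in I$ with $\varphi(\varepsilon) = 1$. The class $\sigma(\varepsilon)$ has the same two properties, so $\sigma(\varepsilon) = \varepsilon$. The analog of $\varphi$ for $R_0$ is an isomorphism, so $\pr_0(\varepsilon) = 1$. Finally, the map
\[
(\pr_0, 1 - \sigma) \colon \prod_{k \geq 0} \one \to \one \times \prod_{k \geq 1} \one
\]
is an equivalence, and it sends $\varepsilon - 1$ to zero in $K(2)$-homology. Thus $1 = \varepsilon \in I$, contradicting Lemma~\ref{le:not-nilpotent}.
\end{proof}

\section{Power operations and \texorpdfstring{$v_1$}{v1}-torsion}\label{se:power}

In this section, $B$ denotes an arbitrary $T(2)$-local $E_\infty$-ring with $\T$-action. We study the condition that $v^J a_\la^n$ is divisible by $a_\la^{n+1}$ modulo $p$.

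\begin{defn}
For $n \geq 0$, let $Q_n$ be the cofiber of $a_\la^{n+1} \colon S^{-\la} \to S^{n\la}$. It is the finite free $\T$-spectrum $\Si S((n+1)\la)_+ \sm S^{-\la}$. Let $q_n \colon S^0 \to Q_n$ be the image of $a_\la^n$, and put
\[
x_n(B) := \io \sm 1 \sm q_n \in \pi_0 (V \sm B \sm Q_n)^{h\T}.
\]
We say that $x_n(B)$ is \Def{$v$-torsion} if $v^J x_n(B) = 0$ for some $J$.
\end{defn}

\subsection{A uniform bound}

\begin{prop}\label{pr:uniform}
For each $n$ there is an integer $J_n$, independent of $B$, such that if $x_n(B)$ is $v$-torsion, then $v^{J_n} x_n(B) = 0$.
\end{prop}

We will take the $p^{\text{th}}$ smash power of a relation $v^J x_n(B) = 0$ and extract from it a relation with smaller exponent. This takes two lemmas, in which we write $a = a_{\br}$. The first shows that the exponent drops by a definite proportion.

\begin{lem}\label{le:Mahowald}
There are integers $m \geq 1$ and $N$ with the following property. For $r \geq 1$, put $j = 1 + (m-1)r$. Then there is a $C_p$-map
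\[
\omega_r \colon V^{\sm p} \sm S^{dj - dmr\rho} \to V \sm \one \sm S^{N\br}
\]
whose composite with the suspension of $(v^{mr} \io)^{\sm p} \colon S^{dmr\rho} \to V^{\sm p}$ is $a^N v^j \io$.
\end{lem}

\begin{proof}
We suppress representation spheres, and work on $V \sm V^{\sm p}$ with trivial action on the first factor. Let $\theta = v^{\sm p}$. By Lemma~\ref{le:Euler-nilpotent}, some power $a^{N_0}$ is null on $V/v$ after smashing with $\one$. By Theorem~\ref{th:HS}, we can choose $m$ such that $dm \geq N_0$ and $v^m \sm 1 = 1 \sm v^m$ on $V \sm V$. The first condition gives a factorization
\[
a^{dm} = w \circ v
\]
on $V \sm \one$, for some equivariant $\one$-linear map $w$.

Regard $V^{\sm p}$ as the norm of $V$, a finite genuine $C_p$-spectrum with geometric fixed points $V$. On geometric fixed points, $\theta$ induces $v$ and $a$ induces the identity. So the maps $(1 \sm \theta^m) a^{dm}$ and $v^m \sm 1$ have the same geometric fixed points. As their source is finite, they agree after multiplication by some $a^{N_1}$. Passing to Borel $\one$-modules, we obtain
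\[
a^{N_1} (w \sm \theta^m) (v \sm 1) = a^{N_1} (v^m \sm 1).
\]
Induction on $r$ gives $a^{N_1} (w \sm \theta^m)^r (v \sm 1) = a^{N_1} (v^j \sm 1)$. Evaluating on $\io \sm \io^{\sm p}$ yields
\begin{equation}\label{eq:Mahowald}
a^{N_1} \, (w^r v \io) \sm (v^{mr} \io)^{\sm p} = a^{N_1} \, (v^j \io) \sm \io^{\sm p}.
\end{equation}
For large $N_2$, the identity of $V$ lifts to a genuine map $\kappa \colon V^{\sm p} \to V \sm S^{N_2 \br}$ with $\kappa \circ \io^{\sm p} = a^{N_2} \io$. Take $N = N_1 + N_2$ and $\omega_r = \mu \circ \bigl( (a^{N_1} w^r v \io) \sm \kappa \bigr)$. The claim follows from~\eqref{eq:Mahowald}.
\end{proof}

The second lemma removes the power of $a$ at a bounded cost.

\begin{lem}\label{le:retraction}
For each $N$ there is an integer $c$ with the following property. Let $U$ be a $T(2)$-local spectrum with trivial $C_p$-action, and let $x \in \pi_*(V \sm U)$. If $a^N x = 0$ in $\pi_* (V \sm U \sm S^{N\br})^{hC_p}$, then $v^c x = 0$.
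\end{lem}

\begin{proof}
We first show that $x$ is killed by some power of $v$. The hypothesis implies that the image of $x$ in $(V \sm U)^{hC_p}$ is $\Nm(y)$ for some $y \in \pi_* (V \sm U)_{hC_p}$. Let $\bar{y}$ be the image of $y$ under the collapse map $(V \sm U)_{hC_p} \to V \sm U$. By Theorem~\ref{th:Tate}, we have $|BC_p|_2 \, x = \bar{y}$.

The same argument applies to the image of $x$ in the $K(1)$-local spectrum $L_1(V \sm U)$. Since $|BC_p|_1 = 1$, it shows that $x = \bar{y}$ there. Hence $(1 - |BC_p|_2) x$ maps to zero in $L_1(V \sm U)$. The element $|BC_p|_2$ is zero in $K(2)$-homology, so it acts nilpotently on $M \sm \one$ by Theorem~\ref{th:HS}. Therefore $1 - |BC_p|_2$ is a unit in $\pi_0 \one$. It follows that $x$ maps to zero in $L_1(V \sm U) = v^{-1} V \sm U$.

If there were no uniform $c$, we could choose pairs $(U_i, x_i)$ satisfying the hypothesis, with $v^i x_i \neq 0$. After suspending, we may take each $x_i$ in degree zero. The element $(x_i)$ of $\pi_0(V \sm \prod_i U_i)$ then contradicts the preceding paragraph.
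\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:uniform}]
Let $J$ be least with $v^J x_n(B) = 0$, and assume $J > 0$. Let $m$ be as in Lemma~\ref{le:Mahowald}, and put $r = \lceil J/m \rceil$. Then there is a $\T$-map $y \colon S^{dmr} \to V \sm B \sm S^{-\la}$ with
\[
(v^{mr} \io) \sm 1 \sm a_\la^n = a_\la^{n+1} y.
\]
Take $p^{\text{th}}$ smash powers and multiply in $B$. This gives an equation of $(\T \times C_p)$-maps. The $p^{\text{th}}$ power of $a_\la$ is $a_{\la \otimes \rho} = a_\la \, a_{\la \otimes \br}$, so the right side remains divisible by $a_\la^{n+1}$. Hence
\begin{equation}\label{eq:power}
(v^{mr} \io)^{\sm p} \sm 1 \sm q_n \sm a_{\la \otimes \br}^n = 0
\end{equation}
as a map to $V^{\sm p} \sm B \sm Q_n \sm S^{n \la \otimes \br}$.

The group $\T \times C_p$ acts freely on $S((n+1)\la) \times S(n \la \otimes \br)$. So $Q_n \sm S(n \la \otimes \br)_+$ is finite free, and some power $a^{N'}$ is null on it. Thus $Q_n \sm a^{N'}$ factors through $Q_n \sm a_{\la \otimes \br}^n$, and we may replace $a_{\la \otimes \br}^n$ by $a^{N'}$ in~\eqref{eq:power}. Applying $\omega_r$, extended $B$-linearly, we get
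\[
a^{N+N'} \, v^{1 + (m-1)r} \, x_n(B) = 0
\]
in $\pi_* (V \sm U \sm S^{(N+N')\br})^{hC_p}$. Here $U = (B \sm Q_n)^{h\T}$ is $T(2)$-local and has trivial $C_p$-action. The integer $N + N'$ depends only on $n$. Lemma~\ref{le:retraction} therefore gives a constant $c$, depending only on $n$, with
\[
J \leq c + 1 + (m-1) r \leq c + 1 + \frac{m-1}{m} (J + m - 1).
\]
So $J \leq m(c+1) + (m-1)^2$.
\end{proof}

\subsection{From height one to height two}

\begin{prop}\label{pr:Tate-vanishes}
If $x_n(B)$ is $v$-torsion for some $n$, then $(K(2) \sm B)^{t\T} = 0$.
\end{prop}

We prepare for the proof by recalling the total power operation at height $2$. Let $E$ be Morava $E$-theory of height $2$, with maximal ideal $\fm \subset E_0$ and residue field $\F$. Fix a coordinate $t \in E^0(B\T)$. Let $u \in E_0$ be the coefficient of $t^p$ in the $p$-series. Then $E_0/p = \F[[u]]$, and $u$ is a unit multiple of $v_1$ modulo $p$.

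Write $\tau$ for the restriction of $t$ to $BC_p$. The ring $E^0(BC_p) = E_0[[\tau]]/[p](\tau)$ is finite free over $E_0$, and its transfer ideal is generated by $[p](\tau)/\tau$. Modulo $p$ we have $[p](\tau) = \tau^p h(\tau)$, where $h(0) = u$ and $h$ has Weierstrass degree $e := p^2 - p$. Put
\[
\cO = \F[[u, \tau]] / h(\tau).
\]
This is a discrete valuation ring with uniformizer $\tau$, in which $u$ has valuation $e$. It is free over $\F[[u]]$ on $1, \tau, \ldots, \tau^{e-1}$.

For a $K(2)$-local $E_\infty$-$E$-algebra $A$, the total power operation is a natural multiplicative map
\[
P \colon \pi_0 A \to \pi_0 A^{hC_p} = \pi_0 A \otimes_{E_0} E^0(BC_p).
\]
It is additive modulo the transfer ideal, and it reduces to the $p^{\text{th}}$ power modulo $\tau$; see~\cite{BMMS86}. Since $\cO$ is a quotient of $E^0(BC_p)$ in which the transfer vanishes, $P$ induces a ring homomorphism $\Psi \colon \pi_0 A \to \pi_0 A \otimes_{E_0} \cO$.

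\begin{lem}\label{le:valuation}
The element $\Psi(u) \in \cO$ has valuation $p-1$.
\end{lem}

\begin{proof}
Take $A = E^{h\T}$. The power operation carries a Thom class of $\la$ to a Thom class of $\la \otimes \rho$. So $\phi(t) := \Psi(t) \in \cO[[t]]$ is a unit multiple of $\prod_{i=0}^{p-1} (t +_F [i](\tau))$, where $F$ is the formal group law. Its constant term is zero, and its linear coefficient $\phi_1$ has valuation $p-1$.

Naturality for $[p] \colon B\T \to B\T$ gives $\Psi([p](t)) = \phi([p](t))$. We have $[p](t) \equiv u t^p$ modulo $(p, t^{p+1})$. Comparing coefficients of $t^p$ gives $\Psi(u) \phi_1^p = \phi_1 u$. So $\Psi(u)$ has valuation $e - (p-1)^2 = p-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:Tate-vanishes}]
Put
\[
\widehat{B} = L_{K(2)}(E \sm B), \qquad H = \widehat{B}^{h\T}, \qquad T = L_{K(2)} \widehat{B}^{t\T}.
\]
The map $H \to T$ is a map of $K(2)$-local $E_\infty$-$E$-algebras~\cite{NS18}. Let $D$ be its fiber, with boundary map $\partial \colon \pi_0 T \to \pi_{-1} D$. The ring $T$ is an algebra over $T_0 = L_{K(2)} E^{t\T}$, and $\pi_0 T_0 = E_0((t))^\wedge_\fm$. Call $g \in \pi_0 T_0$ \emph{polar} if its reduction in $\F((t))$ has a pole. For $c \geq 0$, consider the statement
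\begin{equation}\tag{$*_c$}
\text{there is a polar element $g$ with } u^c \, \partial g \in p \, \pi_{-1} D.
\end{equation}

\medskip
\noindent
Step 1: $(*_c)$ holds for some $c$. The Thom isomorphism identifies $(\widehat{B} \sm S^{j\la})^{h\T}$ with $t^{-j} H$, and hence $(\widehat{B} \sm Q_n)^{h\T}$ with $t^{-n} H / tH$. Multiplication by $t^{-1}$ maps this spectrum to $T/H = \Si D$, and takes $q_n$ to $\partial(t^{-1})$. So $v^c x_n(B) = 0$ implies $(*_c)$, with $g = t^{-1}$.

\medskip
\noindent
Step 2: $(*_c)$ implies $(*_{c-1})$ for $c \geq 1$. The fiber $D$ is a non-unital $E_\infty$-$E$-algebra, so there is a power operation
\[
P \colon \pi_{-1} D \to \pi_{-1} (D \sm S^{\br})^{hC_p} \cong \pi_{-1} D \otimes_{E_0} E^0(BC_p).
\]
It satisfies $P(zx) = P(z) P(x)$ for $z \in E_0$. It also satisfies
\[
P(\partial g) = a_{\br} \, \partial P(g).
\]
To see this, view $g$ as a map of arrows from $0 \to S$ to $H \to T$. The fiber of $0 \to S$ is $S^{-1}$, and its multiplication $S^{-\rho} \to S^{-1}$ is dual to the diagonal $S^1 \to S^{\rho}$, which is $\Si a_{\br}$.

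Apply $P$ to an equation $u^c \, \partial g = p x$, and reduce to $\cO$. There $P(p)$ becomes zero, and $a_{\br}$ has valuation $(p-1)/2$. By Lemma~\ref{le:valuation},
\[
\tau^{c(p-1) + (p-1)/2} \, \partial \Psi(g) = 0 \quad \text{in } (\pi_{-1} D / p) \otimes_{\F[[u]]} \cO.
\]
Since $p \geq 3$ and $c \geq 1$, we have $c(p-1) + (p-1)/2 \leq ce - 1$. Therefore
\[
u^{c-1} \tau^{e-1} \, \partial \Psi(g) = 0.
\]
Let $\ell \colon \cO \to \F[[u]]$ extract the coefficient of $\tau^{e-1}$, and let $g' \in \pi_0 T_0$ lift $(1 \otimes \ell)(\tau^{e-1} \Psi(g))$. Then $u^{c-1} \partial g'$ is divisible by $p$. Modulo $\fm$ we have $\tau^e = 0$, so $g' \equiv g^p$. Thus $g'$ is polar.

\medskip
\noindent
Step 3: $(*_0)$ implies the conclusion. Choose an associative $E$-algebra structure on $E/\fm$. Then $H/\fm = (E/\fm \sm B)^{h\T}$ is a ring, and
\[
T/\fm = (E/\fm \sm B)^{t\T} = (H/\fm)[t^{-1}].
\]
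By $(*_0)$, the reduction of some polar element lifts to $y \in \pi_0(H/\fm)$. Write this reduction as $t^{-j} f$, with $j \geq 1$ and $f \in \F[[t]]^\times$. Then $t^N (f - t^j y) = 0$ in $\pi_0(H/\fm)$ for some $N$. The element $f - t^j y$ restricts to a unit of $\pi_0(E/\fm \sm B)$, so it is a unit. Hence $t^N = 0$ and $T/\fm = 0$. Since $K(2)$ is a retract of $E/\fm$, this finishes the proof.
\end{proof}

\begin{cor}\label{co:not-torsion}
For every $n$ there is a $k$ such that $x_n(R_k)$ is not $v$-torsion.
\end{cor}

\begin{proof}
Otherwise, Proposition~\ref{pr:uniform} gives $v^{J_n} x_n(R_k) = 0$ for all $k$, and so $v^{J_n} x_n(R) = 0$. Proposition~\ref{pr:Tate-vanishes} then contradicts Proposition~\ref{pr:Tate-nonzero}.
\end{proof}

\section{Adams operations on the \texorpdfstring{$T(2)$}{T(2)}-local sphere}\label{se:Adams}

In this section, we reinterpret Corollary~\ref{co:not-torsion} in terms of the action of $\Ga$ on mod $p$ $K$-homology. For $r \geq 1$, let $\Ga_r = 1 + p^r \Z_p$. For any spectrum $W$, each element of $K_* W$ is fixed by some $\Ga_r$, since it comes from a finite spectrum.

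\begin{defn}
A spectrum $W$ has \Def{level $r$} if $\Ga_r$ acts trivially on $K_* W$.
\end{defn}

Spectra of level $r$ are closed under suspensions, retracts and filtered colimits. If two terms of a cofiber sequence have level $r$, then the third has level $r+1$. Indeed, $(\gamma - 1)^2 = 0$ on its $K$-homology for $\gamma \in \Ga_r$, and so $\gamma^p = 1$.

\begin{thm}\label{th:T2}
The $T(2)$-local sphere does not have level $r$ for any $r$.
\end{thm}

\begin{proof}
Suppose that $\one$ has level $r$. Fix $k$, write $C = C_{p^k}$, and put
\[
Y_j = (K \sm B_k \sm S^{j\la})^{hC}.
\]
The norm of $K \sm B_k$ is an equivalence, because its cofiber is a module over $K^{tC} = 0$. This norm factors as
\[
K \sm (B_k)_{hC} \to K \sm B_k^{hC} \to Y_0.
\]
So the $\Ga$-equivariant map $K_* \one \to \pi_* Y_0$ is surjective, and $\Ga_r$ acts trivially on the ring $\pi_* Y_0$. This ring contains the image of the class $t = \la - 1 \in K^0(BC)$, and
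\[
\psi^{1+p^r}(1+t) = (1+t)(1 + t^{p^r}).
\]
Hence $t^{p^r} = 0$ in $\pi_* Y_0$. Under the Thom isomorphism, $a_\la \colon Y_j \to Y_{j+1}$ is multiplication by $t$, up to a unit. So $a_\la^{p^r}$ is zero on $\pi_* Y_j$ for all $j$.

By Theorem~\ref{th:height1}, the spectrum $(v^{-1} V \sm B_k \sm S^{j\la})^{hC}$ is the fiber of a self map of $Y_j$, compatibly with $a_\la$. So $a_\la^n$ is zero on its homotopy groups for $n = 2p^r$. Using~\eqref{eq:coinduction}, we see that $x_n(R_k)$ maps to zero in
\[
(v^{-1} V \sm R_k \sm Q_n)^{h\T} = v^{-1} (V \sm R_k \sm Q_n)^{h\T}.
\]
This equality holds because $Q_n$ is finite free. Thus $x_n(R_k)$ is $v$-torsion for all $k$, contradicting Corollary~\ref{co:not-torsion}.
\end{proof}

We now return to the unlocalized sphere. Let
\[
\Pi = \prod_{(i,n) \in \N \times \Z} S^n.
\]

\begin{cor}\label{co:product}
The spectrum $\Pi$ does not have level $r$ for any $r$.
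\end{cor}

\begin{proof}
Suppose that $\Pi$ has level $r$. Every countable product of spheres is a retract of $\Pi$. So every countable product of suspensions of $V$ has level $r+1$. Put $M_j = V/v^j$. For any integers $n_j$, the spectrum $\prod_{j \geq 1} \Si^{n_j} M_j$ is the cofiber of a map between two such products, so it has level $r+2$.

Each $M_j \sm \one$ is the telescope of a $v_2$-self map of $M_j$. A product of sequential colimits is the filtered colimit, over all ways to choose one stage in each sequence, of the products of those stages. So $\prod_j (M_j \sm \one)$ has level $r+2$.

The telescope $v^{-1} V$ is $T(2)$-acyclic, which implies that $V \sm \one$ is the homotopy limit of the tower $M_j \sm \one$. It is therefore the fiber of a self map of $\prod_j (M_j \sm \one)$, and has level $r+3$. Since $K_* \one$ embeds in $K_*(V \sm \one)$, this contradicts Theorem~\ref{th:T2}.
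\end{proof}

\section{Ghosts between finite spectra}\label{se:ghosts}

In this section, we prove the main theorem. The spectrum $\Pi$ enters through the natural isomorphism
\begin{equation}\label{eq:product}
\pi_j(X \sm \Pi) \cong \prod_{(i,n) \in \N \times \Z} \pi_{j-n} X
\end{equation}
for finite $X$. It shows that a ghost between finite spectra remains a ghost after smashing with $\Pi$.

\begin{lem}\label{le:free}
For every $s \geq 0$, there is a homogeneous element $m \in K_* \Pi$ which is fixed by $\Ga_{s+1}$ and whose translates under $\Ga_1 / \Ga_{s+1}$ are linearly independent over $K_*$.
\end{lem}

\begin{proof}
Let $\Delta = \psi^{1+p} - 1$. It acts locally nilpotently on $K_* \Pi$, and an element is fixed by $\Ga_{s+1}$ exactly when it is killed by $\Delta^{p^s}$. By Corollary~\ref{co:product}, some homogeneous element is not killed by $\Delta^{p^s}$. Applying a power of $\Delta$ to it, we find $m$ with $\Delta^{p^s} m = 0$ and $\Delta^{p^s - 1} m \neq 0$. This element generates a free module over $\F_p[\Ga_1 / \Ga_{s+1}] = \F_p[\Delta]/\Delta^{p^s}$. Elements of the same degree that are independent over $\F_p$ are independent over $K_*$.
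\end{proof}

\begin{thm}\label{th:main}
Let $p$ be an odd prime, and let $f \colon X \to Y$ be a map of finite spectra.
\begin{enumerate}
\item If $\pi_*(V \sm f) = 0$, then $K_* f = 0$.
\item If $f$ is a composite of two ghosts between finite spectra, then $K_* f = 0$.
\item If $f$ is a ghost, $p \cdot \id_X = 0$ and $p \cdot \id_Y = 0$, then $KU_* f = 0$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) By~\eqref{eq:product}, the map $V \sm f \sm \Pi$ is a ghost. Inverting $v$, we see that $L_1 V \sm f \sm \Pi$ is a ghost as well. By Theorem~\ref{th:height1}, every $\Ga$-invariant element of $K_*(X \sm \Pi)$ lifts to $\pi_*(L_1 V \sm X \sm \Pi)$. So $f \sm \Pi$ kills all $\Ga$-invariant elements.

It then kills all $\Ga_1$-invariant elements. Indeed, such an element is a sum of eigenvectors for the subgroup of order $p-1$ in $\Ga$, and each eigenvector becomes $\Ga$-invariant after multiplication by a power of the Bott class.

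Choose $s$ such that $\Ga_{s+1}$ acts trivially on $K_* X$. Put $G = \Ga_1 / \Ga_{s+1}$, and let $m$ be as in Lemma~\ref{le:free}. For a homogeneous element $x \in K_* X$, the element
\[
z = \sum_{\gamma \in G} \gamma x \otimes \gamma m \ \in \ K_* X \otimes_{K_*} K_* \Pi \cong K_*(X \sm \Pi)
\]
is $\Ga_1$-invariant. So $\sum_\gamma f(\gamma x) \otimes \gamma m = 0$. The elements $\gamma m$ are linearly independent, and hence $f(x) = 0$.

\smallskip
(2) The spectrum $V$ has two cells, so a composite of two ghosts is zero on mod $p$ homotopy. Now apply (1).

\smallskip
(3) By Theorem~\ref{th:HS}, we may choose $v_1$-self maps of $X$ and $Y$ which commute with $f$. Their telescopes are $L_1 X$ and $L_1 Y$. So $L_1(f \sm \Pi)$ is a ghost, by~\eqref{eq:product}. As in (1), it follows that $f \sm \Pi$ kills all $\Ga_1$-invariant elements of $KU_*(X \sm \Pi)$.

Let $\delta \colon V \to S^1$ be the pinch map, and let $\beta$ be the Bockstein on $K_* \Pi$. Since $p \cdot \id_X = 0$, there are maps $\pi \colon V \sm X \to X$ and $\nu \colon \Si X \to V \sm X$ with $\io \pi + \nu \delta = \id$. Let $x \in KU_* X$ be homogeneous, with reduction $\bar{x} \in K_* X$, and choose $G$ and $m$ as before. The element
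\[
z = \sum_{\gamma \in G} \pi_*(\gamma \bar{x} \otimes \gamma m) \in KU_*(X \sm \Pi)
\]
is $\Ga_1$-invariant, so $f$ kills it. Using $\io \pi = \id - \nu \delta$, the reduction of $z$ modulo $p$ is
\[
\sum_{\gamma \in G} \gamma \bar{x} \otimes \gamma m \ \pm \ \sum_{\gamma \in G} \nu_*(\gamma x) \otimes \gamma \beta m.
\]
The degrees of $m$ and $\beta m$ have opposite parity, so $f$ kills each of the two sums separately. Hence $f(\bar{x}) = 0$, which means that $f(x)$ is divisible by $p$ in $KU_* Y$. As $p$ kills $KU_* Y$, we conclude that $f(x) = 0$.
\end{proof}

\begin{ex}\label{ex:alpha}
Let $X = C\alpha_1 \sm V$, where $\alpha_1 \in \pi_{2p-3} S$. Let $i \colon V \to X$ be the inclusion and $q \colon X \to \Si^d V$ the projection. For every $N$, the map $i v^N q$ is non-zero on $K$-theory. By Theorem~\ref{th:main}(3), it is not a ghost. In other words, there is an element $z \in \pi_* V$ with
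\[
\alpha_1 z = 0 \qquad \text{and} \qquad v^N z \notin \alpha_1 \cdot \pi_* V.
\]
No such element exists $K(1)$-locally, where the kernel and image of $\alpha_1$ on $\pi_* L_1 V$ coincide. For $N \geq 1$, none exists on the Adams--Novikov $E_2$ term either, since $i v q$ realizes the basic algebraic ghost of Ma and Xu~\cite[\S 1]{MX26}. The same map therefore shows that Theorem~\ref{th:main}(3) fails in both of these settings.
\end{ex}

\begin{ex}\label{ex:CP}
Let $\phi \colon \CP^N \to \CP^N$ be the power map of degree $1+p$. On mod $p$ Brown--Peterson cohomology it is given by the $(1+p)$-series of the formal group law. By~\cite[\S 1]{MX26}, it therefore acts as the identity on the Adams--Novikov $E_2$ term of $\CP^N \sm V$. On the other hand, in mod $p$ $K$-theory we have $(\phi - 1)^{p^s} = \phi^{p^s} - 1$, which is non-zero for $N \geq p^{s+1}$. By Theorem~\ref{th:main}(1), the map $(\phi - 1)^{p^s}$ is then non-zero on the mod $p$ stable homotopy groups of $\CP^N$. So $\phi - 1$ supports arbitrarily long chains of hidden extensions as $N$ grows.
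\end{ex}

\begin{rem}
The detecting classes come from the $K$-theory of the cyclic groups $C_{p^k}$. This suffices at height $1$, because the Adams operations form a $p$-adic Lie group of dimension one. We do not know whether Theorem~\ref{th:main}(1) remains true with $K(n)$ in place of $K$ for $n \geq 2$. Nor do we know whether every ghost between finite spectra vanishes in integral $K$-theory.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bar17} T.~Barthel, \emph{Auslander--Reiten sequences, Brown--Comenetz duality, and the $K(n)$-local generating hypothesis}, Algebr. Represent. Theory \textbf{20} (2017).

\bibitem{BH18} T.~Barthel and D.~Heard, \emph{Algebraic chromatic homotopy theory for $BP_*BP$-comodules}, Proc. Lond. Math. Soc. \textbf{117} (2018).

\bibitem{Beh12} M.~Behrens, \emph{The homotopy groups of the $E(2)$-local sphere at $p>3$, revisited}, Adv. Math. \textbf{230} (2012).

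\bibitem{Bou79} A.~K. Bousfield, \emph{The localization of spectra with respect to homology}, Topology \textbf{18} (1979).

\bibitem{BG95} R.~R. Bruner and J.~P.~C. Greenlees, \emph{The Bredon--L\"offler conjecture}, Experiment. Math. \textbf{4} (1995).

\bibitem{BMMS86} R.~R. Bruner, J.~P. May, J.~E. McClure and M.~Steinberger, \emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math. 1176, Springer, 1986.

\bibitem{BHLS23} R.~Burklund, J.~Hahn, I.~Levy and T.~M. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem{CSY21} S.~Carmeli, T.~M. Schlank and L.~Yanovski, \emph{Ambidexterity and height}, Adv. Math. \textbf{385} (2021).

\bibitem{CSY24} S.~Carmeli, T.~M. Schlank and L.~Yanovski, \emph{Chromatic cyclotomic extensions}, Geom. Topol. \textbf{28} (2024).

\bibitem{Chr98} J.~D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. \textbf{136} (1998).

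\bibitem{CF17} J.~D. Christensen and M.~Frankland, \emph{Higher Toda brackets and the Adams spectral sequence in triangulated categories}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem{Dev90} E.~S. Devinatz, \emph{$K$-theory and the generating hypothesis}, Amer. J. Math. \textbf{112} (1990).

\bibitem{Dev98} E.~S. Devinatz, \emph{The generating hypothesis revisited}, in: Stable and unstable homotopy, Fields Inst. Commun. 19, Amer. Math. Soc., 1998.

\bibitem{Fre66} P.~Freyd, \emph{Stable homotopy}, in: Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966.

\bibitem{GS96} J.~P.~C. Greenlees and H.~Sadofsky, \emph{The Tate spectrum of $v_n$-periodic complex oriented theories}, Math. Z. \textbf{222} (1996).

\bibitem{Hah16} J.~Hahn, \emph{On the Bousfield classes of $H_\infty$-ring spectra}, arXiv:1612.04386.

\bibitem{HS98} M.~J. Hopkins and J.~H. Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998).

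\bibitem{Hov07} M.~Hovey, \emph{On Freyd's generating hypothesis}, Q. J. Math. \textbf{58} (2007).

\bibitem{Kuh04} N.~J. Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. \textbf{157} (2004).

\bibitem{MSXZ26} S.~Ma, X.~D. Shi, Z.~Xu and S.~Zhang, \emph{Equivariant generating hypotheses for finite groups}, arXiv:2609.24390.

\bibitem{MX26} S.~Ma and Z.~Xu, \emph{Generating hypotheses along the motivic deformation}, arXiv:2609.15253.

\bibitem{MR93} M.~E. Mahowald and D.~C. Ravenel, \emph{The root invariant in homotopy theory}, Topology \textbf{32} (1993).

\bibitem{Mil81} H.~R. Miller, \emph{On relations between Adams spectral sequences, with an application to the stable homotopy of a Moore space}, J. Pure Appl. Algebra \textbf{20} (1981).

\bibitem{NS18} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018).

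\end{thebibliography}

\end{document}
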